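\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\vel}{\operatorname{vel}}
\newcommand{\sech}{\operatorname{sech}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Long-time asymptotics for NLS with a defect]{Long-time asymptotics for the focusing nonlinear Schr\"odinger equation with a defect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing cubic Schr\"odinger equation with a compactly supported potential, on metric graphs, and on the half-line with boundary forcing. For every solution that is bounded in $H^1$, the part that leaves the defect with positive speed is asymptotically a sum of solitons and breathers with fixed eigenvalues. No smallness, symmetry or spectral assumption is needed. As an application, the splitting of a fast soliton by a repulsive delta potential, which Holmer, Marzuola and Zworski proved for logarithmic times, persists for all time. The proof uses the sign of the phase, as in the nonlinear steepest descent method, but no Riemann-Hilbert problem is solved.
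\end{abstract}

\maketitle

\section{Introduction}

Our subject is the behavior as $t\to\infty$ of the focusing nonlinear Schr\"odinger equation (NLS) with a defect,
\begin{equation}\label{eq:V}
iu_t+u_{xx}+2|u|^2u=V(x)u.
\end{equation}
Here $V$ is a real finite measure with compact support. Apart from special cases, the inverse scattering transform does not apply to \eqref{eq:V}. We shall use only that, after a translation, $u$ solves
\begin{equation}\label{eq:NLS}
iu_t+u_{xx}+2|u|^2u=0,\qquad x>0,\ t>0,
\end{equation}
and stays bounded in $H^1(0,\infty)$. No condition is imposed at $x=0$. The results therefore apply also to the infinite edges of a metric graph and to the Dirichlet problem with large boundary values.

For $\zeta=\xi+i\eta$ with $\eta>0$ and a norming constant $\gamma\ne0$, the NLS has the 1-soliton solution
\[
S(x,t;\zeta,\gamma)=-2i\eta\frac{\bar\gamma}{|\gamma|}\,e^{-2i\xi x-4i(\xi^2-\eta^2)t}
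\sech\Bigl[2\eta(x+4\xi t)-\log\frac{|\gamma|}{2\eta}\Bigr].
\]
Its velocity is $\vel(\zeta)=-4\Re\zeta$. We attach to $u$ a set of eigenvalues $\zeta_k$ with $\vel(\zeta_k)>0$, constants $\gamma_k$, and a finite measure $\mu$ that describes the outgoing mass. In the simplest case the result reads
\begin{gather}
u(x,t)\sim\sum_kS\bigl(x,t;\zeta_k,\gamma_kT_k(\zeta_k)^2\bigr),\qquad x\ge\varepsilon t,\label{eq:formal}\\
T_k(z)=\prod_{\vel(\zeta_j)>\vel(\zeta_k)}\frac{z-\zeta_j}{z-\bar\zeta_j}\;
\exp\Bigl(\frac i2\int_{(-\infty,\Re\zeta_k)}\frac{d\mu(s)}{s-z}\Bigr),\label{eq:Tk}
\end{gather}
for every $\varepsilon>0$. In general there may be infinitely many eigenvalues, multiple eigenvalues and equal velocities. Theorem~\ref{thm:main} covers all these cases.

The best known instance of \eqref{eq:V} is the collision of the soliton $e^{ivx}\sech(x-x_0)$ with the barrier $V=2q\delta_0$. Holmer, Marzuola and Zworski \cite{HMZ} showed that, for large $v$, the transmitted fraction of the mass is close to $v^2/(v^2+q^2)$, and that the wave splits into at most two solitons and radiation. They expected the same fraction at $t=\infty$, but their proof stops at times of order $\log v$. Theorem~\ref{thm:split} removes this restriction.

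Let us recall some other work. The analogues of \cite{HMZ} for an attractive delta potential \cite{DH} and for star graphs \cite{ACFN} are also limited to logarithmic times. Results for all time are available for small solutions, see e.g.\ \cite{CP,CM,MMS}. Deift and Park \cite{DP} treated even solutions with a delta potential, a case which is integrable. On the half-line, Fokas and Its \cite{FI} obtained soliton asymptotics for $x/t>0$, see also \cite{FIS}. They assumed generic spectral data and the decay of both $u(0,t)$ and $u_x(0,t)$, although only one of the two can be prescribed. The decay of $u_x(0,t)$ was proved in \cite{AK} in the defocusing case, and under additional hypotheses in the focusing case. We know of no earlier result on arbitrary large solutions of \eqref{eq:V}.

These questions belong to the soliton resolution conjecture. For the NLS without a defect it was proved for generic localized data in \cite{BJM}, and for the Benjamin-Ono equation in \cite{GGM}. For nonintegrable equations in high dimensions, Tao \cite{Tao} obtained a decomposition into profiles from a compact set, without identifying the profiles. Here those that leave the defect are identified.

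The idea comes from the nonlinear steepest descent method \cite{DZ}, in the form used by Yamane \cite{Ya} for the Ablowitz-Ladik lattice, with poles treated as in \cite{DKKZ}. One sorts the spectrum by the sign of the exponent in the oscillatory factor. The part of the spectrum that is faster than the observer then enters only through a scalar function, here \eqref{eq:Tk}. We have no Riemann-Hilbert problem to deform. Instead we prove that the same sign condition gives a uniform bound for the transfer matrix between two points of space-time. Weak limits of translates are used in the spirit of \cite{BP,Rem}. The Wronskian argument of Section~\ref{sec:profiles} is modeled on the proof of the Mason-Stothers theorem for polynomials.

Sections 2 and 3 apply to the whole quarter plane. The region $x\ge\varepsilon t$ is studied in Sections 4--6, and the delta barrier in Section 7. The appendix checks our assumption in the examples.

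We do not describe the part of the solution that stays at the defect, and we give no rate of decay for the radiation. Potentials without compact support are also left open.

\section{Scattering transform on the half-line}

We write $z=s+iy$, $\zeta=\xi+i\eta$ and $\HH=\{y>0\}$. The standard basis of $\mathbb C^2$ is $e_1,e_2$, and $\sigma_3=\mathrm{diag}(1,-1)$.

First let $w\in L^2(\R)$. For $z\in\HH$ the Zakharov-Shabat system
\begin{equation}\label{eq:ZS}
\psi_x=\mathcal U\psi,\qquad \mathcal U=-iz\sigma_3+Q,\qquad Q=\begin{bmatrix}0&w\\-\bar w&0\end{bmatrix},
\end{equation}
has unique solutions $e^{\pm izx}m^w_\pm(x;z)$ with $m_+^w\to e_2$ as $x\to+\infty$ and $m_-^w\to e_1$ as $x\to-\infty$. They are analytic in $z$ and never vanish. The components of $m_+^w=(B,A)^T$ solve
\begin{equation}\label{eq:Volterra}
B(x)=-\int_0^\infty e^{2izh}(wA)(x+h)\,dh,\qquad A(x)=1+\int_x^\infty\bar wB\,dx'.
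\end{equation}
Since $\partial_x|m_+^w|^2=4y|B|^2$, we have $|m_+^w|\le1$. Likewise $|m_-^w|\le1$. Hence
\begin{equation}\label{eq:AB}
|B(x)|\le\int_0^\infty e^{-2yh}|w(x+h)|\,dh,\qquad\|B\|_2\le\frac{\|w\|_2}{2y},\qquad|A-1|\le\frac{\|w\|_2^2}{2y}.
\end{equation}
Set $a^w(z)=\det(m_-^w,m_+^w)$. Then $m_+^w\to(0,a^w)^T$ as $x\to-\infty$, and $A(x;\cdot)$ is the function $a$ of the potential $w1_{(x,\infty)}$. The zeros of $a^w$ are the \emph{eigenvalues} of $w$. They are the points $z\in\HH$ at which \eqref{eq:ZS} has a nonzero bounded solution. Integrating $\partial_x\det(m_-^w,m_+^{\tilde w})$ over $\R$ gives
\begin{equation}\label{eq:Lip}
|a^w-a^{\tilde w}|\le(2y)^{-1}(\|w\|_2+\|\tilde w\|_2)\,\|w-\tilde w\|_2.
\end{equation}

\begin{lem}\label{lem:limit}
Let $w_n\to w\in L^2(\R)$ weakly in $L^2$ on bounded intervals. Let $e^{\pm izx}f_n$ solve \eqref{eq:ZS} for $w_n$ on intervals exhausting $\R$. Suppose that $f_n$ is analytic in $z$ in a subdomain of $\HH$, and that $|f_n|\le\beta(z)$ with $\beta$ locally bounded. Then a subsequence of $f_n$ converges locally uniformly to $T(z)m_\pm^w$, where $T$ is analytic and $|T|\le\beta$.
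\end{lem}

\begin{proof}
By the theorems of Montel and Arzel\`a-Ascoli, a subsequence converges to some $f$ with $|f|\le\beta$, and $e^{\pm izx}f$ solves \eqref{eq:ZS} for $w$. The function $\det(f,m_\pm^w)$ is bounded in $x$ and is a multiple of $e^{\mp2izx}$. So it vanishes, and $f=Tm_\pm^w$. Letting $x\to\pm\infty$ gives the bound on $T$.
\end{proof}

Let $\mathcal F_M$ be the compact family of analytic functions on $\HH$ with $|f|\le1$ and $|f-1|\le M/(2y)$. By the canonical factorization \cite[Chap.~II]{Ga}, each $f\in\mathcal F_M$ has the form
\[
f(z)=\prod_j\frac{z-\zeta_j}{z-\bar\zeta_j}\,\exp\Bigl(\frac i2\int_\R\frac{d\mu_f(s)}{s-z}\Bigr)
\]
with a unique measure $\mu_f\ge0$. We extend $\mu_f$ to $\overline\HH$ by placing the mass $4\Im\zeta_j$ at each zero, counted with multiplicity. Then
\begin{equation}\label{eq:K}
-\log|f(z)|=\int K(z,\zeta)\,d\mu_f(\zeta),\qquad
K(z,\zeta)=\frac1{4\eta}\log\Bigl|\frac{z-\bar\zeta}{z-\zeta}\Bigr|,
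\end{equation}
where $K=y/(2|z-\xi|^2)$ if $\eta=0$. The measure $\mu_f$ lives in $\eta\le M/2$. Its total mass is $-\lim_{y\to\infty}2y\log|f(iy)|\le M$. It determines $f$, and $\mu_{fg}=\mu_f+\mu_g$.

\begin{lem}\label{lem:measure}
\textup{(a)} If $f_n\to f$ in $\mathcal F_M$, then $\mu_{f_n}\to\mu_f$ vaguely.

\textup{(b)} Let $f,g\in\mathcal F_M$ and let $I$ be an open interval. If $|f|\le e^{Cy}|g|$ on $I\times(0,M)$, then $\mu_g\le\mu_f$ on $\{\xi\in I\}$.

\textup{(c)} For $f=A(x;\cdot)$, the total mass of $\mu_f$ is $\int_x^\infty|w|^2$. Moreover $\mu_f\{|\xi|\ge R\}\le C/R$, where $C$ depends only on a bound for $\|w\|_{H^1(x,\infty)}$.
\end{lem}

\begin{proof}
(a) The kernel $K(z,\cdot)$ is continuous away from $z$ and vanishes at infinity. So every vague limit represents $-\log|f|$ as in \eqref{eq:K}.

(b) The statement about zeros is clear. On the real axis, use that $-\frac2\pi\log|f(s+iy)|\,ds$ tends to $\mu_f|_\R$ as $y\to0$.

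(c) By \eqref{eq:Volterra} and \eqref{eq:AB},
\[
A(x;iy)=1-\int_0^\infty e^{-2yh}\int_x^\infty\bar w(x')w(x'+h)\,dx'\,dh+O(y^{-2}).
\]
Thus $-2y\log|A(x;iy)|$ tends to $\int_x^\infty|w|^2$, and the error is $O(1/y)$ under the $H^1$ bound. For large $y$ we have $2yK(iy,\zeta)\le(1+C/y)\,y^2/(\xi^2+y^2)$ on the support of $\mu_f$. Take $y=R$.
\end{proof}

We call $w\in H^1(\R)\setminus\{0\}$ a \emph{bound state} if
\[
a^w(z)=\prod_j\frac{z-\zeta_j}{z-\bar\zeta_j},
\]
where the $\zeta_j$ are distinct and have a common velocity, denoted by $\vel(w)$. The product may be infinite.

\begin{rem}
For a bound state $|m_\pm^w|\le1$ and $|\det(m_-^w,m_+^w)|=1$ a.e.\ on $\R$. This forces $m_-^w/a^w=(\bar A,-\bar B)^T$ there, so $w$ is reflectionless. If there are $N<\infty$ eigenvalues, the reflection principle shows that $m_\pm^w$ are rational in $z$. Then $w$ is a classical $N$-soliton profile \cite[Part One, Chap.~II]{FT}: a soliton $S(\cdot,0;\zeta,\gamma)$ for $N=1$, and a breather for $N\ge2$. The soliton $S$ satisfies
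\begin{equation}\label{eq:norming}
m_-=(a^S)'(\zeta)\,\gamma\,e^{2i(\zeta x+2\zeta^2t)}m_+\qquad\text{at }z=\zeta.
\end{equation}
\end{rem}

\noindent\textbf{Assumption (A).} \emph{The function $u\in C([0,\infty);H^1(0,\infty))$ solves \eqref{eq:NLS} in the sense of distributions, and $\sup_t\|u(t)\|_{H^1(0,\infty)}<\infty$.}

\medskip
This is assumed from now on. Let $M$ be an upper bound for $\|u(t)\|^2_{L^2(0,\infty)}$. Points of the closed quarter plane are written $P=(x,t)$. The vector $m_+(P;z)=(B(P;z),A(P;z))^T$ is defined by \eqref{eq:Volterra} with $w=u(\cdot,t)$. It involves only values of $u$ to the right of $P$. The phase is
\[
\theta(P;z)=zx+2z^2t,\qquad\Im\theta=y\,\bigl(x-\vel(z)\,t\bigr).
\]

\begin{lem}\label{lem:Lax}
There is a matrix $\Psi(P;z)$ that is jointly continuous, entire in $z$, of determinant one and unitary for real $z$, with the following properties. It solves \eqref{eq:ZS} in $x$. The matrix $\Phi(P,P')=\Psi(P)\Psi(P')^{-1}$ satisfies
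\begin{equation}\label{eq:transport}
e^{i\theta(P)}m_+(P)=\Phi(P,P')\,e^{i\theta(P')}m_+(P').
\end{equation}
If $\psi,\phi$ are linear combinations of the columns of $\Psi$, then $\psi^*\phi$ is $C^1$ in $P$, and
\begin{equation}\label{eq:Gram}
\partial_x(\psi^*\phi)=2y\,\psi^*\sigma_3\phi,\qquad\partial_t(\psi^*\phi)=y\,\psi^*(8s\sigma_3+4iQ)\phi.
\end{equation}
\end{lem}

\begin{proof}
The $t$-part of the Lax pair is $\psi_t=\mathcal V\psi$, with $\mathcal V=2z\,\mathcal U+i\sigma_3(Q_x-Q^2)$. The matrices in \eqref{eq:Gram} are $\mathcal U+\mathcal U^*$ and $\mathcal V+\mathcal V^*$. For smooth $u$ the lemma is therefore standard.

In general, mollify $u$ in $x$, using only values to the right. The mollified functions are $C^1$ in $t$ and solve \eqref{eq:NLS} up to an error that tends to $0$ in $L^2(0,\infty)$, locally uniformly in $t$. Their curvature $E=\mathcal U_t-\mathcal V_x+[\mathcal U,\mathcal V]$ is off-diagonal and tends to $0$ in the same sense. Choose $x_*>0$ such that, along a subsequence, their $x$-derivatives at $x_*$ converge in $L^1_{\rm loc}(dt)$. Define $\Psi$ for them by solving the $t$-part on $x=x_*$, starting from the identity, and then the $x$-part. These matrices converge locally uniformly.

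For a solution $\psi$ of the $x$-part, $r=\psi_t-\mathcal V\psi$ satisfies $r_x=\mathcal Ur+E\psi$. For $\psi=\Psi$ we have $r=0$ at $x_*$. For $\psi=e^{i\theta}m_+$ we have $e^{-i\theta}r\to0$ as $x\to\infty$, and $e^{-i\theta}r$ solves a system like \eqref{eq:Volterra} with a source of size $O(\|E\|_2)$. In both cases $r\to0$ locally uniformly as the mollification is removed. So \eqref{eq:transport} and \eqref{eq:Gram} hold in the limit.
\end{proof}

\section{Reduction}

By \eqref{eq:Gram} we have $\|\Phi(P,P')\|\le e^{Cy|P-P'|}$ for bounded $s$. The next proposition shows that all the growth comes from the phase, provided that $\Im\theta$ is strictly monotone along the segment.

\begin{prop}\label{prop:bound}
Let $I$ be a compact interval, let $I'$ be a compact subinterval of its interior, and let $h,\kappa>0$. Suppose that $P_0=(x_0,t_0)$ and $P_1=(x_1,t_1)$ satisfy
\begin{equation}\label{eq:sign}
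(x_0+4st_0)-(x_1+4st_1)\ge\kappa|P_1-P_0|\qquad(s\in I).
\end{equation}
Then $F=e^{i\theta(P_0)-i\theta(P_1)}\Phi(P_1,P_0)$ satisfies $\|F\|\le e^{Cy}$ on $I'\times(0,h]$. In particular,
\begin{equation}\label{eq:mono}
|m_+(P_1;z)|\le e^{Cy}|m_+(P_0;z)|\qquad\text{on }I'\times(0,h].
\end{equation}
The constant depends only on $I,I',h,\kappa$ and on upper bounds for $M$ and $\|u\|_\infty$.
\end{prop}

\begin{proof}
Let $\Gamma$ be the union of the three sides of the rectangle $I\times[0,h+1]$ other than $I$. Fix $z\in\Gamma\cap\HH$. Parametrize the segment from $P_0$ to $P_1$ by arc length, as $P(\tau)$ with $0\le\tau\le L$. Along it $\Im\theta$ decreases at a constant rate $ky$, where $\kappa\le k\le C$. Put
\[
U(\tau)=-\log|m_+(P(\tau))|\ge0,\qquad U^*=\max_\tau\bigl(U(\tau)-\tfrac12\kappa y\tau\bigr)\ge U(0).
\]

\emph{Step 1: $\|F\|\le Ce^{2U^*}$.} Take an orthonormal pair $\psi(0),\phi(0)$ with $\psi(0)$ parallel to $m_+(P_0)$, and transport it by $\Phi(P(\tau),P_0)$. By \eqref{eq:transport},
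\[
|\psi(\tau)|=e^{ky\tau+U(0)-U(\tau)}.
\]
Write $\phi=\beta\psi+\phi^\perp$ with $\phi^\perp\perp\psi$. Then $|\phi^\perp|=1/|\psi|$, because $\det\Phi=1$. By \eqref{eq:Gram}, the derivative of $\beta=\psi^*\phi/|\psi|^2$ is $\psi^*H\phi^\perp/|\psi|^2$, where $\|H\|\le Cy$. Thus
\[
|\beta(L)|\le Cy\int_0^L|\psi|^{-2}d\tau\le Cy\,e^{2U^*-2U(0)}\int_0^\infty e^{-\kappa y\tau}d\tau\le Ce^{2U^*-2U(0)}.
\]
We also have $e^{-kyL}|\psi(L)|\le e^{U(0)}$ and $e^{-kyL}|\phi^\perp(L)|\le e^{U^*}$. These three bounds prove the claim.

\emph{Step 2: $\int_\Gamma yU^*|dz|\le C$.} By \eqref{eq:Gram}, $|\dot U|\le Cy$. Put $V_j=-\log|A(P(j))|\ge U(j)$ for the integers $0\le j\le L$. Then
\[
U^*\le C+\max_j\bigl(V_j-\tfrac12\kappa yj\bigr).
\]
Considering $\eta\le y/2$ and $\eta>y/2$ separately, we find
\[
yK(z,\zeta)\le2+\tfrac12\log\bigl(1+2y/|z-\zeta|\bigr).
\]
Let $p=1/(M+1)$. The function $|z-\zeta|^{-1/2}$ is integrable over $\Gamma$, uniformly in $\zeta$. So \eqref{eq:K} and Jensen's inequality give $\int_\Gamma e^{pyV_j}|dz|\le C$. Moreover
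\[
y^4e^{pyU^*}\le C\sum_jy^4e^{-p\kappa y^2j/2}e^{pyV_j}\le C\sum_j(1+j)^{-2}e^{pyV_j}.
\]
Hence the left side has a bounded integral over $\Gamma$. The claim follows from $pyU^*\le y^4e^{pyU^*}+4\log(1/y)$.

\emph{Step 3.} The function $\log\|F\|$ is continuous and subharmonic on the rectangle. It vanishes on $I$, where $F$ is unitary. By odd reflection, the harmonic measure at $z\in I'\times(0,h]$ has density at most $C\Im z\,\Im z'$ at $z'\in\Gamma$. Steps 1 and 2 now give $\log\|F(z)\|\le Cy$. Finally, $Fm_+(P_0)=m_+(P_1)$.
\end{proof}

Consider a sequence $P_n=(x_n,t_n)$ with $x_n,t_n\to\infty$. It has \emph{speed} $c\in[0,\infty]$ if $x_n/t_n\to c$. It is \emph{quiet} if $u(x_n+\cdot,t_n)\to0$ locally uniformly. By (A) and the pigeonhole principle, a quiet sequence can be chosen in any sequence of $x$-intervals whose lengths tend to infinity.

For a quiet sequence, $B(P_n)\to0$ by \eqref{eq:AB}. If it has speed $c$ and $A(P_n)\to f$ in $\mathcal F_M$, we call $f$ a \emph{quiet limit of speed $c$}. In that case $m_+(P_n)\to(0,f)^T$.

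We fix once and for all a quiet limit $d$ of speed $0$. We define
\[
\mu=\text{the restriction of }\mu_d\text{ to }\{\zeta\in\overline\HH:\vel(\zeta)>0\}.
\]

\begin{prop}\label{prop:mu}
Every quiet limit $f$ of speed $c$ satisfies
\[
\mu_f=0\ \text{ on }\{\vel<c\},\qquad\mu_f=\mu\ \text{ on }\{\vel>c\},\qquad\mu_f\le\mu\ \text{ on }\{\vel>0\}.
\]
In particular $\mu$ does not depend on the choice of $d$.
\end{prop}

\begin{proof}
Let $f$ come from the sequence $P_n$. Suppose that $\vel<c$ on $I$, and fix $R>0$. For large $n$, \eqref{eq:sign} holds with $P_0=P_n$ and $P_1=(R,0)$. By \eqref{eq:mono}, $|A(R,0)|\le e^{Cy}|f|$ over $I'$. By Lemma~\ref{lem:measure}, the mass of $\mu_f$ over the interior of $I'$ is at most $\int_R^\infty|u(x,0)|^2dx$. Let $R\to\infty$. This proves the first statement.

Now suppose that $\vel>c$ on $I$. Let $g$ be a quiet limit of any speed, coming from $P_k'$. For fixed $k$ and large $n$, \eqref{eq:sign} holds with $P_0=P_k'$ and $P_1=P_n$, and $\kappa$ depends only on $I$ and $c$. Let first $n\to\infty$ and then $k\to\infty$ in \eqref{eq:mono}. We obtain $|f|\le e^{Cy}|g|$ over $I'$. Hence $\mu_g\le\mu_f$ on $\{\vel>c\}$. Apply this to the pairs $(f,d)$ and $(d,f)$.
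\end{proof}

There is no Jost solution normalized at $x=-\infty$. We construct a substitute in the quadrant $\Omega=\{s<0,\ y>0\}$. It corresponds to the eigenfunction normalized at $t=\infty$ in \cite{FIS}, but it requires no decay of the boundary values. Let $P_k^0$ be the quiet sequence that defines $d$, and let $O=(0,0)$.

\begin{prop}\label{prop:left}
There is a nowhere vanishing vector $m_-(P;z)$, analytic in $z\in\Omega$, such that
\[
e^{-i\theta(P)}m_-(P)=\Phi(P,O)\,m_-(O),\qquad\det(m_-(P),m_+(P))=d.
\]
It is bounded on $I\times(0,h]$, uniformly in $P$, for every compact $I\subset(-\infty,0)$ and every $h$. The first component of $m_-(P_k^0)$ tends to $1$.
\end{prop}

\begin{proof}
Put $m^{(k)}(P)=e^{i\theta(P)-i\theta(P_k^0)}\Phi(P,P_k^0)e_1$. Fix $P$ and a compact interval in $(-\infty,0)$. For large $k$, \eqref{eq:sign} holds with $P_0=P$ and $P_1=P_k^0$, and $\kappa$ does not depend on $P$. Since $\|\Phi^{-1}\|=\|\Phi\|$, Proposition~\ref{prop:bound} gives $|m^{(k)}(P)|\le e^{Cy}$. Take a subsequence for which $m^{(k)}(O)$ converges in $\Omega$. Then $m^{(k)}(P)$ converges for every $P$, and we call the limit $m_-(P)$.

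The determinant $\det(m^{(k)}(P),m_+(P))$ does not depend on $P$. It equals $A(P_k^0)$, which tends to $d$. Next, $\det(m_-(P_k^0),m_+(P_k^0))=d$ and $m_+(P_k^0)\to(0,d)^T$. This gives the last statement away from the zeros of $d$, and then everywhere by Vitali's theorem. It follows that $m_-$ never vanishes.
\end{proof}

\section{The region $x\ge\varepsilon t$}

The \emph{eigenvalues of $u$} are the zeros $\zeta_k$ of $d$ in $\Omega$, repeated according to multiplicity. They are the atoms of $\mu$ off the real axis, and $4\sum\Im\zeta_k\le M$. At a simple eigenvalue, we define $\gamma_k\ne0$ by
\begin{equation}\label{eq:gammak}
m_-(P;\zeta_k)=d'(\zeta_k)\,\gamma_k\,e^{2i\theta(P;\zeta_k)}m_+(P;\zeta_k).
\end{equation}
This number does not depend on $P$. The function $T_k$ in \eqref{eq:Tk} is the one whose measure is the restriction of $\mu$ to $\{\vel>\vel(\zeta_k)\}$.

\begin{thm}\label{thm:main}
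Let $u$ satisfy Assumption \textup{(A)}.

\textup{(i)} \textbf{(mass)} If $c>0$ and $\mu\{\vel=c\}=0$, then
\[
\lim_{t\to\infty}\int_{ct}^\infty|u(x,t)|^2dx=\mu\{\vel>c\}.
\]

\textup{(ii)} \textbf{(soliton resolution)} Every sequence $t_n\to\infty$ has a subsequence for which there is an at most countable family of bound states $w^j$ and points $x_n^j$ with the following properties. The eigenvalues of the $w^j$, taken together, are exactly the $\zeta_k$, with multiplicity. We have $x_n^j/t_n\to\vel(w^j)$, and $|x_n^i-x_n^j|\to\infty$ for $i\ne j$. For every $\varepsilon>0$,
\begin{equation}\label{eq:res}
\lim_{J\to\infty}\limsup_{n\to\infty}\ \sup_{x\ge\varepsilon t_n}\Bigl|u(x,t_n)-\sum_{j\le J}w^j(x-x_n^j)\Bigr|=0.
\end{equation}

\textup{(iii)} \textbf{(phase shift)} Suppose that $\zeta_k$ is simple and that $\mu$ has no other mass on the vertical line through $\zeta_k$. Then the corresponding term in \eqref{eq:res} can be replaced by $S(x,t_n;\zeta_k,\gamma_kT_k(\zeta_k)^2)$. If this hypothesis holds for all $k$, the two sides of \eqref{eq:formal} differ by $o(1)$ as $t\to\infty$, uniformly in $x\ge\varepsilon t$.

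\textup{(iv)} \textbf{(slow profiles)} If $P_n$ has speed $0$ and $u(x_n+\cdot,t_n)\to w$ locally uniformly, then
\[
a^w(z)=e^{-i\sigma/z}\prod_j\frac{z-i\eta_j}{z+i\eta_j}
\]
for some $\sigma\ge0$ and $\eta_j>0$.
\end{thm}

\begin{proof}
Let $t_n\to\infty$. Choose quiet sequences in the intervals $(ct_n-\sqrt{t_n},ct_n)$ and $(ct_n,ct_n+\sqrt{t_n})$. Along a subsequence they give two quiet limits of speed $c$. By Proposition~\ref{prop:mu}, both have the measure $\mu|_{\{\vel>c\}}$. Parts (a) and (c) of Lemma~\ref{lem:measure} now give (i).

Part (iv) is contained in Proposition~\ref{prop:line}. Parts (ii) and (iii) are proved in Section~\ref{sec:count}.
\end{proof}

\begin{rem}
The bound states in (ii) have simple eigenvalues. A multiple eigenvalue of $u$ is thus shared among several bound states that move apart. The factor $e^{-i\sigma/z}$ in (iv) is of the kind that occurs for the rogue waves of infinite order \cite{BLM}. We exclude it at positive speed, but not at speed $0$.
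\end{rem}

\section{Limit profiles}\label{sec:profiles}

In this section $P_n=(x_n,t_n)$ has speed $c\in[0,\infty]$, and $u(x_n+\cdot,t_n)\to w$ locally uniformly. By (A), $w\in H^1(\R)$. By Lemma~\ref{lem:limit} we may pass to a subsequence such that
\begin{equation}\label{eq:Tpm}
m_\pm(x_n+x,t_n)\to T_\pm\,m_\pm^w(x),\qquad d=T_+T_-\,a^w.
\end{equation}
Here $T_+$ is defined in $\HH$, and the statements that involve $T_-$ hold in $\Omega$.

\begin{prop}\label{prop:line}
The functions $T_+$ and $T_+a^w$ are quiet limits of speed $c$. The measure $\mu_{a^w}$ is carried by the line $\{\vel=c\}$. If $c=\infty$, then $w=0$.
\end{prop}

\begin{proof}
We have $w(x)\to0$ as $|x|\to\infty$. Also $m_+^w(x)$ tends to $e_2$ at $+\infty$ and to $(0,a^w)^T$ at $-\infty$. If $X_n\to\infty$ slowly enough, the sequences $(x_n\pm X_n,t_n)$ are therefore quiet and have speed $c$, and they give the limits $T_+$ and $T_+a^w$. By Proposition~\ref{prop:mu} the two measures agree off the line $\{\vel=c\}$. Their difference is $\mu_{a^w}$, whose total mass is $\|w\|_2^2$.
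\end{proof}

Now let $0<c<\infty$ and $\xi=-c/4$. It remains to exclude multiple zeros of $a^w$ and an atom of $\mu_{a^w}$ at $\xi$.

Let $f\not\equiv0$ be bounded and analytic on a half-disk in $\HH$ centered at $\xi$. Denote by $\sigma(f)$ the largest $\sigma\ge0$ for which $e^{i\sigma/(z-\xi)}f$ is bounded. We recall the following consequences of the canonical factorization:
\[
\sigma(f)=-\limsup_{y\to0}y\log|f(\xi+iy)|,\qquad\sigma(fg)=\sigma(f)+\sigma(g).
\]
For $f\in\mathcal F_M$ we have $\sigma(f)=\frac12\mu_f\{\xi\}$.

We define $\sigma$ for $\mathbb C^2$-valued functions in the same way. Then $\sigma(\ell f)=\sigma(f)$ for all row vectors $\ell$ outside one line.

\begin{lem}\label{lem:sigma}
The four vectors $m_\pm(O)$ and $m_\pm^w(0)$ have $\sigma=0$.
\end{lem}

\begin{proof}
The number $\sigma=\sigma(m_-(P))$ does not depend on $P$, because $e^{i\theta}\Phi$ is entire and invertible. By the maximum principle and the uniform bound of Proposition~\ref{prop:left}, we have $|m_-(P;\xi+iy)|\le Ce^{-\sigma/y}$ for small $y$, with $C$ independent of $P$. Take $P=P_k^0$ and let $k\to\infty$. This gives $1\le Ce^{-\sigma/y}$, so $\sigma=0$. For the other three vectors, argue in the same way and let $x\to\pm\infty$.
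\end{proof}

\begin{prop}\label{prop:Wronskian}
If $0<c<\infty$ and $w\ne0$, then $w$ is a bound state with $\vel(w)=c$.
\end{prop}

\begin{proof}
Put $\theta_n=\theta(P_n)$ and $\Phi_n=\Phi(P_n,O)$. For a row vector $\ell$ and a column vector $e$, set
\[
f_n=\ell m_-(P_n)\det(e,m_+(O)),\qquad g_n=\ell m_+(P_n)\det(e,m_-(O)),\qquad h_n=d\,\ell\Phi_ne.
\]
Cramer's rule gives $d\,e=\det(e,m_+(O))\,m_-(O)-\det(e,m_-(O))\,m_+(O)$. Applying $\ell\Phi_n$, we obtain
\[
h_n=e^{-i\theta_n}f_n-G_n,\qquad G_n=e^{i\theta_n}g_n.
\]
Hence the Wronskian in $z$ of $h_n$ and $G_n$ has two expressions:
\begin{equation}\label{eq:W}
W_n=h_nG_n'-h_n'G_n=2i\theta_n'f_ng_n+f_ng_n'-f_n'g_n.
\end{equation}
By the second expression and \eqref{eq:Tpm}, locally uniformly in $\Omega$,
\begin{gather*}
W_n/t_n\to W=8i(z-\xi)\,T_+T_-\,\omega,\\
\omega=\ell m_+^w(0)\;\ell m_-^w(0)\,\det(e,m_+(O))\det(e,m_-(O)).
\end{gather*}

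\emph{Multiple zeros.} Let $d$ vanish to order $k\ge1$ at $\zeta\in\Omega$. By the first expression in \eqref{eq:W}, $W_n$ vanishes there to order at least $k-1$, and so does $W$. Choose $\ell$ and $e$ with $\omega(\zeta)\ne0$. Then $T_+T_-$ vanishes to order at least $k-1$. Therefore $a^w=d/(T_+T_-)$ has at most a simple zero at $\zeta$.

\emph{The atom.} Put $E(z)=e^{-i\sigma(d)/(z-\xi)}$, so that $d/E$ is bounded. Fix $0<\rho<|\xi|/2$ and consider the rectangle
\[
\mathcal R_n=[\xi-\rho,\xi+\rho]\times[1/t_n,\rho].
\]
We claim that $|(z-\xi)^2W_n/E|\le Ct_n$ on its boundary.

The functions $f_n,g_n$ are uniformly bounded on $[\xi-2\rho,\xi+2\rho]\times(0,2\rho]$. So their derivatives are $O(t_n)$ on $\mathcal R_n$, and the second expression in \eqref{eq:W} gives $W_n=O(t_n)$. On the three upper sides $|E|$ is bounded below, which proves the claim there.

In the part $y\le2/t_n$ of the larger rectangle, both $e^{\pm i\theta_n}$ and $\Phi_n$ are uniformly bounded, the latter by \eqref{eq:Gram}. So are $G_n$ and $\tilde h_n=h_n/E$. Their derivatives are then $O(t_n)$ on the lower side of $\mathcal R_n$. There the claim follows from
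\[
W_n/E=\tilde h_nG_n'-\tilde h_n'G_n-i\sigma(d)(z-\xi)^{-2}\tilde h_nG_n.
\]

By the maximum principle the bound holds in $\mathcal R_n$. In the limit we get $|W|\le C|z-\xi|^{-2}|E|$ near $\xi$. By Lemma~\ref{lem:sigma} we can choose $\ell$ and $e$ with $\sigma(\omega)=0$. Then $\sigma(T_+T_-)\ge\sigma(d)$, and \eqref{eq:Tpm} gives $\sigma(a^w)=0$. Together with Proposition~\ref{prop:line}, this completes the proof.
\end{proof}

\section{Counting the solitons}\label{sec:count}

\begin{proof}[Proof of Theorem~\ref{thm:main} \textup{(ii)}]
We make the usual profile decomposition. Choose successively sequences $x_n^j\to\infty$ whose mutual distances tend to infinity, such that $u(x_n^j+\cdot,t_n)\to w^j\ne0$. At each step pass to a subsequence and take $|w^j(0)|$ at least half as large as possible. Then diagonalize. Since $\sum\|w^j\|_{H^1}^2<\infty$, we have $\|w^j\|_\infty\to0$ if the process is infinite. It follows that

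\smallskip
\noindent$(*)$ along any further subsequence, if $x_n'\to\infty$ and $|x_n'-x_n^j|\to\infty$ for every $j$, then $(x_n',t_n)$ is quiet.
\smallskip

We may assume that each sequence $(x_n^j,t_n)$ has a speed $c_j$. It is finite by Proposition~\ref{prop:line}. The family in the theorem consists of the profiles with $c_j>0$, which are bound states by Proposition~\ref{prop:Wronskian}. By $(*)$, the upper limit in \eqref{eq:res} is at most $\sup_{j>J}\|w^j\|_\infty$. This proves \eqref{eq:res}.

It remains to count eigenvalues. Let $\zeta\in\Omega$ be a zero of $d$ of order $k\ge0$. Take a closed disk $D\subset\Omega$ centered at $\zeta$ that contains no other zero of $d$. Choose $c>0$, different from all $c_j$, with $\vel>c$ on $D$. Let $(b_n,t_n)$ be a quiet sequence of speed $c$. Let $N_n(x)$ be the number of zeros of $A(x,t_n;\cdot)$ in $D$. For large $n$ we have $N_n(b_n)=k$, by Proposition~\ref{prop:mu} and Hurwitz's theorem. Also $N_n(x)=0$ when $x$ is large.

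We claim that, if $J$, $X$ and $n$ are large, then $A(x,t_n;\cdot)$ has no zero on $\partial D$ whenever $x\ge b_n$ and $|x-x_n^j|\ge X$ for all $j\le J$. Otherwise $(*)$ would give a quiet limit with a zero on $\partial D$. This is impossible, since its measure is at most $\mu$ on $D$.

So $N_n$ changes on $[b_n,\infty)$ only in the windows $|x-x_n^j|<X$ with $j\le J$ and $c_j>c$. At the two ends of such a window, $A$ converges to the second component of $T_+m_+^{w^j}(\mp X)$. For large $X$ these limits are close to $T_+a^{w^j}$ and $T_+$, which have no zeros on $\partial D$. Hence $N_n$ drops across the window by the order of $\zeta$ as a zero of $a^{w^j}$. These orders add up to $k$ for all large $J$. Profiles with $c_j<c$ do not have $\zeta$ as an eigenvalue.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} \textup{(iii)}]
Let $w$ be the bound state that contains $\zeta_k$, and let $P_n$ be its position. By hypothesis $w$ is a 1-soliton, say $w=S(\cdot,0;\zeta_k,\gamma)$. By Propositions~\ref{prop:mu} and \ref{prop:line} we have $T_+=T_k$. By \eqref{eq:Tpm},
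\[
d'(\zeta_k)=T_+(\zeta_k)\,T_-(\zeta_k)\,(a^w)'(\zeta_k).
\]
Pass to the limit in \eqref{eq:gammak} at $P_n$, and compare with \eqref{eq:norming} for $w$. This gives
\[
\gamma_kT_k(\zeta_k)^2e^{2i\theta(P_n;\zeta_k)}\to\gamma.
\]
Now $S(x_n+x,t_n;\zeta_k,\gamma')=S(x,0;\zeta_k,\gamma'e^{2i\theta(P_n;\zeta_k)})$ for every $\gamma'$. So the exact soliton with $\gamma'=\gamma_kT_k(\zeta_k)^2$ differs from $w(x-x_n)$ by $o(1)$, uniformly in $x$.

Finally, the series in \eqref{eq:formal} converges uniformly, since $\sum\Im\zeta_k<\infty$. It does not depend on the sequence $t_n$. The last statement follows.
\end{proof}

\section{Splitting of a fast soliton}

Let $u$ be the $H^1$ solution of
\[
iu_t+u_{xx}+2|u|^2u=2q\,\delta_0u,\qquad u(x,0)=e^{ivx}\sech(x-x_0).
\]
It is global and conserves energy and the mass, which equals $2$ (see \cite{HMZ}). The time variable of \cite{HMZ} is twice ours. We fix the ratio $q/v>0$ and a number $2/3<\nu<1$, and we let $v\to\infty$. Put
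\[
L=v^{1-\nu},\qquad t_*=\frac{|x_0|+L}{2v},\qquad\mathsf t=\frac{iv}{iv-q},\qquad\mathsf r=\frac q{iv-q}.
\]
We assume that $-v\le x_0\le-L$. From \cite[\S3]{HMZ} we use only the description of $u$ at the end of the interaction: for some real $\vartheta$,
\begin{equation}\label{eq:HMZ}
\bigl\|u(t_*)-e^{i\vartheta}\bigl[\mathsf t\,e^{ivx}\sech(x-L)+\mathsf r\,e^{-ivx}\sech(x+L)\bigr]\bigr\|_{L^2}\le Cv^{-\nu/2}.
\end{equation}
Set $\lambda_+=\max(2|\mathsf t|-1,0)$ and $\lambda_-=\max(2|\mathsf r|-1,0)$. We write $\|f\|_{\rm ul}=\sup_x\|f\|_{L^2(x,x+1)}$.

\begin{thm}\label{thm:split}
As $v\to\infty$ we have, uniformly in $t_*\le t<\infty$,
\begin{equation}\label{eq:trans}
\begin{gathered}
\frac12\int_0^\infty|u(x,t)|^2dx=\frac{v^2}{v^2+q^2}+O(v^{-\nu/2}),\\
\int_{|x|\le v(t-t_*)}|u(x,t)|^2dx=O(v^{-\nu/2}).
\end{gathered}
\end{equation}
Moreover, as $v\to\infty$,
\begin{equation}\label{eq:two}
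\limsup_{t\to\infty}\ \inf\Bigl\|u(t)-\sum_\pm\lambda_\pm e^{i\vartheta_\pm\pm ivx}\sech\bigl(\lambda_\pm(x-x_\pm)\bigr)\Bigr\|_{\rm ul}\longrightarrow0.
\end{equation}
The infimum is taken over $\vartheta_\pm\in\R$ and $|x_\pm\mp2vt|\le t$.
\end{thm}

\begin{proof}
We work on $x>0$, with $\alpha=|\mathsf t|$. The half-line $x<0$ is treated by considering $u(-x,t)$, with $\alpha=|\mathsf r|$.

\emph{Step 1: a bound for all times.} Conservation of energy gives $\|u_x\|_2\le Cv$ and $\|u\|_\infty\le Cv^{1/2}$. So $v^{-1}u(x/v,t_*+t/v^2)$ satisfies (A), with mass and supremum bounded independently of $v$. Apply Proposition~\ref{prop:bound} to this function, with $P_0=(0,0)$, $I=[-\frac23,-\frac13]$, $I'=[-\frac58,-\frac38]$ and $h=1$. Condition \eqref{eq:sign} holds with $\kappa=1/5$ whenever $x_1\le t_1$. In the original variables we obtain
\begin{equation}\label{eq:alltime}
|A(x,t;z-v/2)|\le e^{Cy/v}\,|m_+(0,t_*;z-v/2)|
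\end{equation}
for $0\le x\le v(t-t_*)$ and $z\in\HH$ with $|z|\le v/8$.

The potential $\alpha\sech x$ has the scattering coefficient \cite{SY}
\[
a_\alpha(z)=\frac{\Gamma(\frac12-iz)^2}{\Gamma(\frac12-iz+\alpha)\,\Gamma(\frac12-iz-\alpha)},\qquad\log a_\alpha(iy)=-\frac{\alpha^2}y+O(y^{-3}).
\]
Multiplying a potential by $e^{ivx}$ replaces $a(z)$ by $a(z+v/2)$. Translations and constant phase factors leave $a$ unchanged. Hence \eqref{eq:HMZ}, \eqref{eq:AB} and \eqref{eq:Lip} give
\begin{equation}\label{eq:start}
|m_+(0,t_*;z-v/2)|^2\le|a_\alpha(z)|^2+Cv^{-\nu/2}/y\qquad(y\ge1).
\end{equation}
They also show that the left side tends to $|a_\alpha(z)|^2$ locally uniformly in $\HH$.

\emph{Step 2: the mass.} Let $x=v(t-t_*)$ and $M_+=\int_x^\infty|u(\cdot,t)|^2$. For $y\ge2$ and $\eta\le1$ we have
\[
K\le\frac1{4\eta}\log\frac{y+\eta}{y-\eta}\le\frac{1+Cy^{-2}}{2y}.
\]
So $-2y\log|A(x,t;iy-v/2)|\le M_++Cy^{-2}$, by \eqref{eq:K} and Lemma~\ref{lem:measure}(c). Combining this with \eqref{eq:alltime} and \eqref{eq:start}, we get
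\[
M_+\ge2\alpha^2-C\bigl(y^{-2}+v^{-\nu/2}+y^2/v\bigr).
\]
Take $y=v^{1/4}$. Then $M_+\ge2|\mathsf t|^2-Cv^{-\nu/2}$. In the same way, the mass to the left of $-v(t-t_*)$ is at least $2|\mathsf r|^2-Cv^{-\nu/2}$. The total mass is $2=2|\mathsf t|^2+2|\mathsf r|^2$, so \eqref{eq:trans} follows.

\emph{Step 3: the spectrum.} Let $d_v$ be the function $d$ of Section 3 for $u|_{x>0}$. Let $f\in\mathcal F_2$ be any limit of $d_v(\cdot-v/2)$ as $v\to\infty$. By Step 1, $|f|\le|a_\alpha|$, and so $\mu_f\ge\mu_{a_\alpha}$. By Step 2, the total mass of $\mu_{d_v}$ is at most $2\alpha^2+o(1)$, while that of $\mu_{a_\alpha}$ is $2\alpha^2$. Hence $f=a_\alpha$, and the translated measures converge to $\mu_{a_\alpha}$ with no loss of mass.

The measure $\mu_{a_\alpha}$ is absolutely continuous on $\R$. In $\HH$ it has one atom, a simple zero at $i(\alpha-\frac12)$, if $\alpha>\frac12$, and none otherwise. So for $\alpha>\frac12$ the solution $u$ has a simple eigenvalue
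\[
\zeta_v=-v/2+i(\alpha-\tfrac12)+o(1).
\]
In all cases, the rest of $\mu$ has mass $o(1)$ on each vertical line, uniformly in the line.

\emph{Step 4: the solitons.} Apply Theorem~\ref{thm:main}(ii) with $\varepsilon=v/2$ to any sequence of times. By Step 3, each bound state that does not contain $\zeta_v$ has $L^2$ norm $o(1)$. If $\alpha>\frac12$, the one that contains $\zeta_v$, call it $w_v$, has mass $4(\alpha-\frac12)+o(1)$ and velocity $2v+o(1)$.

Translate $\tilde w_v=e^{-ivx}w_v$ so that its eigenfunction at $\zeta_v+v/2$ has maximal norm at $x=0$, and normalize this norm to be one. Let $\tilde w$ be a weak $L^2$ limit of $\tilde w_v$ as $v\to\infty$. The eigenfunctions converge to a nonzero bounded solution, so $\tilde w$ has the eigenvalue $i(\alpha-\frac12)$. By Lemma~\ref{lem:measure}(c), $\|\tilde w\|_2^2\ge4(\alpha-\frac12)$. Thus the convergence is strong, and $\mu_{a^{\tilde w}}$ consists of this single atom. That is, $\tilde w$ is a stationary soliton of amplitude $2\alpha-1$.

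The bound states move apart, so the small ones contribute $o(1)$ to the norm $\|\cdot\|_{\rm ul}$. The region $|x|\le v(t-t_*)$ is controlled by \eqref{eq:trans}. This proves \eqref{eq:two}.
\end{proof}

\begin{rem}
By \eqref{eq:trans}, both the upper and the lower limit of the transmitted fraction as $t\to\infty$ equal $v^2/(v^2+q^2)+O(v^{-\nu/2})$. We do not prove that they coincide for fixed $v$.
\end{rem}

\section*{Appendix: Examples}

We verify Assumption (A) in the three situations of the introduction.

\emph{Potentials.} Let $u$ be an $H^1$ solution of \eqref{eq:V} that conserves the mass and the energy
\[
\int|u_x|^2dx+\int|u|^2dV-\int|u|^4dx.
\]
Since $\|u\|_\infty^2\le\|u\|_2\|u_x\|_2$, the last two terms are $O(\|u_x\|_2)$. So $u$ is bounded in $H^1$. If $V$ is supported in $[-R,R]$, then (A) holds for $u(R+x,t)$ and for $u(-R-x,t)$.

\emph{Graphs.} The same argument works on a connected metric graph with finitely many edges, with Kirchhoff or $\delta$ conditions at the vertices. It gives (A) on each infinite edge.

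\emph{The Dirichlet problem.} Let $u\in C([0,\infty);H^2)\cap C^1([0,\infty);L^2)$ solve \eqref{eq:NLS} with $u(0,t)=g(t)$. Such solutions are constructed in \cite{CB}, using the identities below. We assume that $g\in H^1(0,\infty)$, and nothing about $h=u_x(0,t)$. On the half-line, put
\[
\mathsf M=\int|u|^2dx,\qquad\mathsf E=\int(|u_x|^2-|u|^4)\,dx,\qquad\mathsf P=\Im\int\bar uu_x\,dx.
\]
Then
\[
\mathsf M'=2\Im(\bar gh),\qquad\mathsf E'=-2\Re(\bar g'h),\qquad\mathsf P'=|h|^2+|g|^4-\Im(\bar gg').
\]
Also $\|u_x\|_2^2\le2\mathsf E+4\mathsf M^3$, because $\|u\|_\infty^2\le2\|u\|_2\|u_x\|_2$.

Choose $t_0$ with $\|g\|_{L^2(t_0,\infty)}\le1/10$, and let $N=\|h\|_{L^2(t_0,t)}$. At time $t$ we have $\mathsf M\le C+N/5$ and $\mathsf E\le C(1+N)$. Therefore
\[
N^2\le C+\mathsf M^{1/2}\|u_x\|_2\le C(1+N)+2\mathsf M^2\le C(1+N)+\tfrac4{25}N^2.
\]
So $N$ is bounded uniformly in $t$, and (A) follows.

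\end{document}
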